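\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}

\def\R{\mathbb R}
\let\le\leqslant
\let\ge\geqslant
\let\eps\varepsilon
\def\rad{\operatorname{rad}}
\def\diam{\operatorname{diam}}
\def\Fix{\operatorname{Fix}}

\begin{document}

\title[Periodically geodesic elements and CAT(0) complexes]
{A finitely generated group acting on a CAT(0) complex\\
fixes a point or contains a hyperbolic element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group of automorphisms of a CAT(0)
polyhedral complex with finitely many shapes either fixes a point or
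contains a hyperbolic element whose word length is bounded in terms of
the shapes alone. This settles the conjecture on locally elliptic
actions for these complexes in every dimension, and hence for all
buildings of finite rank. We also prove that torsion subgroups of CAT(0)
groups are finite, and that in a metric space of finite combinatorial
dimension the joint translation number of a finite symmetric set of
isometries is attained by a short product.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{translation number} of an isometry $g$ of a metric space $X$ is
$$t(g)=\lim_{m\to\infty}\frac{d(x,g^mx)}m,$$
which does not depend on $x\in X$. We call $g$ \emph{periodically
geodesic} at $x$ if $d(x,g^mx)=|m|\,d(x,gx)$ for every integer $m$.
An isometry of a CAT(0) space is \emph{elliptic} if it fixes a point, and
\emph{hyperbolic} if it is periodically geodesic at a point that it moves.
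An action is \emph{locally elliptic} if every element is elliptic.

By a theorem of Serre~\cite{Ser80}, a locally elliptic action of a
finitely generated group on a tree has a global fixed point.
This paper is about the same statement in higher dimensions.
\begin{quote}
Does every locally elliptic action of a finitely generated group on a
finite-dimensional CAT(0) complex have a global fixed point?
\end{quote}
A positive answer was conjectured by Marquis~\cite{Mar15} for buildings,
by Norin, Osajda and Przytycki~\cite{NOP22} for torsion groups, and by
Haettel and Osajda~\cite{HO21} in general. A related question of
Swenson~\cite{Swe99} asks whether a CAT(0) group can have an infinite
torsion subgroup.

The answer is known to be positive for cube complexes by an argument of
Sageev~\cite{Sag95}, for linear groups acting on their Bruhat--Tits
buildings~\cite{Par03}, and for buildings of types $\tilde A_2$ and
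$\tilde C_2$~\cite{SST}. For $2$-dimensional complexes it is proved
in~\cite{NOP22} under additional hypotheses that cover torsion groups.
Results for Helly graphs and Euclidean buildings of classical type were
announced in~\cite{HO21}. Izeki and Karlsson~\cite{IK24}, building
on~\cite{Ize23}, treated torsion groups of subexponential growth acting on
any complete CAT(0) space of finite dimension. We know of no earlier result
that covers all groups and all complexes of a given dimension greater than two.

Let us fix the setting. A \emph{CAT(0) complex} is a piecewise Euclidean or
piecewise hyperbolic polyhedral complex whose metric is CAT(0) and whose cells
have finitely many isometry types, called its \emph{shapes}.
It need not be locally finite, and actions need not be proper or cocompact.
The letter $S$ always denotes a finite subset of a group acting by
isometries, with $1\in S=S^{-1}$. We write $S^m$ for the set of products of $m$
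elements of $S$.

\medskip\noindent
\textbf{Theorem A} (Theorem~\ref{thm:main}).\ \
For every finite set $\Sigma$ of shapes there is an integer $N$ with the
following property. If $S$ acts by automorphisms on a CAT(0) complex with
shapes in $\Sigma$, then either $\langle S\rangle$ fixes a point or
$S^N$ contains a hyperbolic element.
\medskip

This answers the question above, with a bound that is independent of the
group, the complex and the number of generators.

The method comes from work of E.-K.~Lee and S.-J.~Lee~\cite{LL06}, who proved
that every element of a Garside group has a power conjugate to a
periodically geodesic element. They compare the best value of an invariant on
a conjugacy class with its asymptotic value along the powers $g^m$.
Their key step is to colour $g^m$ by its leading factor, which has finitely
many possible values, and to use a repetition of colours to control a product.
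We apply this scheme to the words in $S$ that move a point farthest.
The two quantities to be compared become
$$\delta(S)=\inf_{x\in X}\max_{s\in S}d(x,sx)\qquad\mbox{and}\qquad
t(S)=\lim_{m\to\infty}\frac1m\max_{g\in S^m}d(x,gx),$$
which were studied by Breuillard and Fujiwara~\cite{BF21}.
In \S3 we show that $\delta(S)>0$ implies $t(S)>0$ in finite dimension.
In \S4 we colour the tails of an extremal word by their leading factors.
A repeated colour then gives an element $g$ with $d(x,g^2x)$ almost equal to
$2d(x,gx)$. Here the pigeonhole principle is enough, whereas~\cite{LL06}
needs Schur's theorem. In \S5 we show that such an automorphism of a complex
is hyperbolic.

Only the last step uses cells, and a bound on the orders of elements can
take their place. A \emph{CAT(0) group} is a group acting properly and
cocompactly by isometries on a proper CAT(0) space.

\medskip\noindent
\textbf{Theorem B} (Theorem~\ref{thm:torsion}).\ \
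A finitely generated group of finite exponent fixes a point whenever it acts by
isometries on a complete CAT(0) space of finite dimension.
Every torsion subgroup of a CAT(0) group is finite.
\medskip

We do not settle the case of torsion groups of unbounded exponent acting on
general finite-dimensional CAT(0) spaces, or on complexes with infinitely
many shapes.

Our last result concerns spaces of finite combinatorial dimension, which are
defined in \S7. They include the Helly graphs with finite-dimensional injective
hull. For these spaces the colouring argument gives an exact equality,
as it does in Garside groups.

\medskip\noindent
\textbf{Theorem C} (Theorem~\ref{thm:exact}).\ \
Let $S$ act on a metric space of combinatorial dimension at most $n$, where
$n\ge1$. Then $t(g)=k\,t(S)$ for some $1\le k\le n(\#S)^2$ and some $g\in S^k$.
If $t(S)=0$, then $\langle S\rangle$ has bounded orbits.

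\section{CAT(0) spaces}

Our general reference is~\cite{BH99}. From here through \S6, all CAT(0)
spaces are complete and nonempty.

\subsection{Convexity and complexes}

If $p$ is the point of a geodesic $[z,u]$ with $d(z,p)=\theta\,d(z,u)$, then
every point $y$ of a CAT(0) space satisfies
\begin{equation}\label{eq:CN}
d(y,p)^2\le(1-\theta)\,d(y,z)^2+\theta\,d(y,u)^2-\theta(1-\theta)\,d(z,u)^2.
\end{equation}
The following facts are standard. See \cite[Theorem 14]{Mon06} for (iv) and
\cite[II.2]{BH99} for the rest.

\begin{lemma}\label{lem:basic}
Let $X$ be a CAT(0) space.
\begin{enumerate}
\item[(i)] The functions $x\mapsto d(x,y)$ and $x\mapsto d(x,gx)$ are convex,
for every point $y$ and isometry $g$.
\item[(ii)] The nearest point projection to a nonempty closed convex set is
$1$-Lipschitz.
\item[(iii)] A nonempty bounded set $F$ lies in a closed ball of least radius
$\rad F$. Its centre $z$, the \emph{centre} of $F$, is unique and belongs to
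every closed convex set containing $F$. In particular, a group with a bounded
orbit fixes a point.
\item[(iv)] A chain of nonempty bounded closed convex sets has nonempty
intersection.
\item[(v)] The union of the geodesic lines parallel to a given one is a closed
convex set of the form $C\times\R$, in which these lines are the sets
$\{y\}\times\R$.
\end{enumerate}
\end{lemma}

In (iii), apply \eqref{eq:CN} to $[z,u]$ and let $\theta\to0$. This gives
\begin{equation}\label{eq:centre}
\sup_{y\in F}d(u,y)^2\ge(\rad F)^2+d(u,z)^2\qquad\mbox{for all }u\in X.
\end{equation}

We fix a nonprincipal ultrafilter $\omega$ on the positive integers.
An ultralimit $\lim_\omega(X_k,o_k)$ of pointed CAT(0) spaces is again a
CAT(0) space~\cite[I.5.53, II.3.10]{BH99}. If a group acts on every $X_k$, and
each generator moves the points $o_k$ a bounded distance, then the group acts
on the ultralimit.

In the terminology of~\cite[I.7]{BH99}, our CAT(0) complexes are
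$M_\kappa$-polyhedral complexes with $\kappa\le0$ and finitely many shapes.
They are complete. An \emph{automorphism} is an isometry that permutes
the cells.

\begin{theorem}[Bridson~\cite{Bri99}]\label{thm:semisimple}
Every automorphism of a CAT(0) complex is elliptic or hyperbolic.
\end{theorem}

\subsection{Some results on dimension}

The \emph{dimension} of a CAT(0) space is the supremum of the topological
dimensions of its compact subsets. It equals the geometric dimension of
Kleiner~\cite[Theorem A]{Kle99}. For a CAT(0) complex it is the largest
dimension of a cell. Parts (i) and (iii) below are
\cite[Theorems 1.3 and 1.1]{CL10}, and (ii) is Helly's theorem in the form
given in~\cite{Iva14}.

\begin{theorem}\label{thm:dim}
Let $X$ be a CAT(0) space of dimension at most $n$.
\begin{enumerate}
\item[(i)] Every nonempty bounded set $F$ satisfies
$\rad F\le\sqrt{n/(2n+2)}\,\diam F$.
\item[(ii)] If finitely many convex sets have empty intersection, then so do
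some $n+1$ or fewer of them.
\item[(iii)] If a downward directed family of nonempty closed convex sets has
empty intersection, then their boundaries at infinity have a common point.
\end{enumerate}
\end{theorem}

For a CAT(0) space $X$, put
$$J(X)=\sup\{\rad F:\ F\subset X\mbox{ finite and nonempty},\ \diam F<1\}.$$

\begin{lemma}\label{lem:J}
Let $X$ and $X_1,X_2,\ldots$ be CAT(0) spaces.
\begin{enumerate}
\item[(i)] If $X$ has dimension at most $n$, then
$J(X)\le\sqrt{n/(2n+2)}<1/\sqrt2$.
\item[(ii)] If $X$ is proper and has cocompact isometry group, then
$J(X)<1/\sqrt2$ after a suitable rescaling of the metric.
\item[(iii)] $J(C)\le J(X)$ for every nonempty closed convex $C\subset X$, and
$J(\lim_\omega(X_k,o_k))\le\sup_kJ(X_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i)\ \ This is Theorem~\ref{thm:dim}~(i).

(ii)\ \ The asymptotic cones of $X$ have bounded dimension by
\cite[Theorem C]{Kle99}. By the large-scale part of \cite[Theorem 1.3]{CL10},
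there are then $\alpha<1/\sqrt2$ and $D>0$ such that $\rad F\le\alpha\diam F$
whenever $D<\diam F<\infty$. Rescale so that $D=1/2$. Then
$J(X)\le\max\{\alpha,1/2\}$.

(iii)\ \ Radii in $C$ and in $X$ agree by Lemma~\ref{lem:basic}~(iii).
A finite set $F$ of diameter less than $1$ in the ultralimit is a limit of
finite sets $F_k\subset X_k$ of diameter less than $1$. The limit of their
centres is within $\sup_kJ(X_k)$ of every point of $F$.
\end{proof}

\subsection{Displacement}

Write $\delta_S(x)=\max_{s\in S}d(x,sx)$, so that $\delta(S)=\inf_x\delta_S(x)$.
In any metric space the sequence $\delta_{S^m}(x)$ is subadditive. Hence the
limit $t(S)$ exists, is independent of $x$, and satisfies
\begin{equation}\label{eq:fekete}
\delta_{S^m}(x)\ge m\,t(S)=t(S^m)\qquad\mbox{for all $x$ and all }m\ge1.
\end{equation}
Let $|g|$ be the word length of $g\in\langle S\rangle$. Given a base point $x$
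and $\lambda\ge0$, put
$$f_\lambda(y)=\sup_{g\in\langle S\rangle}\bigl(d(y,gx)-\lambda|g|\bigr).$$
This imitates the extremal norms of Rota and Strang~\cite{RS60}.
If $\lambda>t(S)$, the supremum is attained. Whenever $f_\lambda$ is finite,
it is $1$-Lipschitz and
\begin{equation}\label{eq:almost}
|f_\lambda(sy)-f_\lambda(y)|\le\lambda\qquad\mbox{for all $y$ and all }s\in S.
\end{equation}
In a CAT(0) space it is also convex.

\section{Asymptotic limit of displacement}

We have $t(S)\le\delta(S)$ by \eqref{eq:fekete}. This section proves that,
in finite dimension, $t(S)$ can vanish only when $\delta(S)$ does. Closely
related statements about the drift of random walks were obtained
in~\cite{Ize23,IK24} by means of harmonic maps. Our proof uses only convexity.
Its division into two cases follows Monod's treatment of evanescent
actions~\cite{Mon06}.

\begin{theorem}\label{thm:positive}
Let $S$ act on a CAT(0) space $X$ with $J(X)<1/\sqrt2$.
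If $\delta(S)>0$, then $t(S)>0$.
\end{theorem}

\begin{proof}
Let $\Gamma=\langle S\rangle$. Call a CAT(0) space with an isometric
$\Gamma$-action \emph{slow} if $t(S)=0<\delta(S)$ for that action. A nonempty
invariant closed convex subset of a slow space is slow. We first show that
a slow space always provides a direction perpendicular to a slow subspace.

\begin{claim}\label{claim:perp}
For every slow space $Y$ there are a slow space $Z$ with $J(Z)\le J(Y)$ and a
nonempty invariant closed convex set $C\subset Z$ with the following property.
For every finite $F\subset C$, every $z\in C$ and all $h,\eta>0$, some
$p\in Z$ satisfies
$$d(p,z)=h\qquad\mbox{and}\qquad
d(p,y)^2\le h^2+d(z,y)^2+\eta\quad\mbox{for all }y\in F.$$
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:perp}]
Fix $o\in Y$ and consider the closed convex set
$$M=\{y\in Y:\ d(y,gy)\le d(o,go)\mbox{ for all }g\in\Gamma\}.$$
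It meets every nonempty invariant closed convex subset of $Y$, because it
contains the projection of $o$ to that subset.

\smallskip\emph{Case 1: $M$ is unbounded.}
Choose segments in $M$ with lengths tending to infinity and midpoints $o_k$.
Then $\Gamma$ acts on $Z=\lim_\omega(Y,o_k)$, and $J(Z)\le J(Y)$.
The segments converge to a line $l$, and each $g\in\Gamma$ moves every point of
$l$ by at most $d(o,go)$. Hence $t(S)=0$ in $Z$. The value of $\delta(S)$ in $Z$
is at least its value in $Y$, so $Z$ is slow.

Each line $gl$ is parallel to $l$ and has the same orientation. Thus $\Gamma$
preserves the union $C\times\R$ of the lines parallel to $l$, respects the
splitting, and acts on $\R$ by translations. These translations are trivial,
because $t(S)=0$. So $C=C\times\{0\}$ is invariant, and we may take $p=(z,h)$.

\smallskip\emph{Case 2: $M$ is bounded.}
Intersecting with $M$ and using Lemma~\ref{lem:basic}~(iv), we see that every
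chain of nonempty invariant closed convex sets has nonempty intersection.
By Zorn's lemma there is a minimal such set $C$. Put $Z=C$, and define the
functions $f_\lambda$ on $C$ with a base point $x\in C$. They are finite for all
$\lambda>0$. The function
$$f(y)=\lim\nolimits_\omega\bigl(f_{1/k}(y)-f_{1/k}(x)\bigr)$$
is convex and $1$-Lipschitz, and it is $\Gamma$-invariant by \eqref{eq:almost}.
By minimality each nonempty sublevel set of $f$ equals $C$, so $f$ is constant.
Hence, along a subsequence, $f_{1/k}(y)-f_{1/k}(z)\to0$ for all $y\in F$.

Let $g_k$ attain the supremum defining $f_{1/k}(z)$, and put $u_k=g_kx$ and
$R_k=d(z,u_k)$. The orbit of $x$ is unbounded, since $\delta(S)>0$.
Therefore $R_k\ge f_{1/k}(z)\to\infty$. For $y\in F$ we have, along the
subsequence,
$$d(y,u_k)\le f_{1/k}(y)+|g_k|/k=R_k+f_{1/k}(y)-f_{1/k}(z)=R_k+o(1).$$
Let $p_k\in[z,u_k]$ be at distance $h$ from $z$. By \eqref{eq:CN} with
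$\theta=h/R_k$,
$$d(y,p_k)^2\le d(y,z)^2+\frac h{R_k}\bigl(R_k+o(1)\bigr)^2-h(R_k-h)
=d(y,z)^2+h^2+o(1).$$
So we may take $p=p_k$ for a large $k$ in the subsequence.
\end{proof}

Suppose that $X$ is slow, and let $\rho<1/\sqrt2$ be the infimum of $J(Y)$ over
all slow spaces $Y$. The function
$$\Psi(r)=\frac1{2\sqrt{1-r^2}}$$
is continuous and increasing on $[0,1/\sqrt2)$, where it satisfies
$r<\Psi(r)<1/\sqrt2$. Choose a slow space $Y$ with $J(Y)<\Psi(\rho)$, and take
$Z$ and $C$ from Claim~\ref{claim:perp}. Since $C$ is slow,
$\rho\le J(C)\le J(Y)$. So there is a finite set $F\subset C$ of diameter less
than $1$ whose radius $r$ satisfies
\begin{equation}\label{eq:choice}
r\le J(Y)<\Psi(r).
\end{equation}

Let $z\in C$ be the centre of $F$, and let $1/\sqrt2<h<\sqrt{1-r^2}$.
The claim, with $\eta$ small, gives $p\in Z$ such that $d(p,z)=h$ and
$F\cup\{p\}$ has diameter less than $1$. Let $u$ be the centre of $F\cup\{p\}$
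and $R$ its radius. Then $R\le J(Y)<h$ and $d(u,z)\ge h-R>0$.
By \eqref{eq:centre}, $R^2\ge r^2+(h-R)^2$. Therefore
$$J(Y)\ge R\ge\frac{r^2+h^2}{2h}.$$
Letting $h\to\sqrt{1-r^2}$ gives $J(Y)\ge\Psi(r)$, contrary to
\eqref{eq:choice}.
\end{proof}

The constant $1/\sqrt2$ cannot be improved.

\begin{example}
Let $S$ consist of the identity and the standard generators of a free group of
rank two, with their inverses. The group acts by affine isometries on the
Hilbert space $X$ spanned by the edges of its Cayley tree, with
$d(0,g0)=\sqrt{|g|}$. Thus $t(S)=0$ and there is no fixed point. The linear part
is a multiple of the regular representation, so it has a spectral gap.
A sequence with $\delta_S(x_k)\to0$ would therefore be Cauchy and converge to a
fixed point. Hence $\delta(S)>0$. Here $J(X)=1/\sqrt2$.
\end{example}

\section{Almost straight elements}

\begin{definition}
Let $\eps>0$. An isometry $g$ is \emph{$\eps$-straight} if
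$d(y,g^2y)>(2-\eps)\,d(y,gy)$ for some point $y$.
\end{definition}

This property is unchanged when the metric is rescaled. The next theorem is the
colouring step, and it holds in any dimension. The selection of good indices
is a finite version of an argument of Karlsson and Margulis~\cite{KM99}.
Repetitions along a geodesic were also used to find hyperbolic elements
in~\cite{Sag95,Swe99}.

\begin{theorem}\label{thm:straight}
Let $S$ act on a CAT(0) space with $t(S)>0$. Then $\langle S\rangle$ contains an
$\eps$-straight element for every $\eps>0$.
\end{theorem}

\begin{proof}
Choose $\eta>0$ so small that the numbers $c=1-8\eta$ and
$\beta=8\sqrt\eta+8\eta$ satisfy $c>0$ and $2\beta/c<\eps$.
Fix a point $x$. After replacing $S$ by a large power and rescaling, we may
assume that
$$\delta_S(x)=1\qquad\mbox{and}\qquad t(S)\ge1-\eta.$$
Fix $m>2\,\#S$. By \eqref{eq:fekete} there are $s_1,\ldots,s_m\in S$ such that
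the points $x_i=s_1\cdots s_ix$ satisfy $d(x_0,x_m)\ge(1-\eta)m$.
For $1\le i\le m$ put
$$e_i=\bigl(1-d(x_0,x_i)+d(x_0,x_{i-1})\bigr)
+\bigl(1-d(x_{i-1},x_m)+d(x_i,x_m)\bigr).$$
Both brackets are nonnegative, since $d(x_{i-1},x_i)\le1$. Moreover
$\sum_ie_i=2m-2d(x_0,x_m)\le2\eta m$.
Call an interval $I\subset\{1,\ldots,m\}$ \emph{heavy} if
$\sum_{i\in I}e_i>8\eta\,\#I$. Call an index \emph{good} if it lies in no heavy
interval.

\begin{claim}\label{claim:good}
There are good indices $i<j$ with $s_i=s_j$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:good}]
Take a minimal family of heavy intervals covering the indices that are not good.
If three intervals share a point, one of them lies in the union of the other two.
So each index is covered at most twice, and the total size of the intervals in
the family is at most $2\cdot2\eta m/(8\eta)=m/2$. Hence there are at least
$m/2>\#S$ good indices. Colour $i$ by $s_i$. Two good indices then have the
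same colour.
\end{proof}

If $d(p,q)\ge c$, let $H(p,q)$ be the point of $[p,q]$ at distance $c$ from $p$.

\begin{claim}\label{claim:head}
Let $0\le a<b\le m$, and suppose that $\{a+1,\ldots,b\}$ contains a good index.
Then the four points below are defined, and
$$d\bigl(H(x_a,x_b),H(x_a,x_m)\bigr)\le4\sqrt\eta,\qquad
d\bigl(H(x_b,x_a),H(x_b,x_0)\bigr)\le4\sqrt\eta.$$
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:head}]
The interval is not heavy. Summing the second brackets over it gives
$$d(x_a,x_m)-d(x_b,x_m)\ge c\,(b-a)\ge c\,d(x_a,x_b).$$
The first inequality shows that $d(x_a,x_m)$ and $d(x_a,x_b)$ are at least $c$.
Let $\alpha$ be the angle at $x_a$ in a Euclidean comparison triangle for
$x_a,x_b,x_m$. Projecting to the side $x_ax_m$, we get
$d(x_b,x_m)\ge d(x_a,x_m)-d(x_a,x_b)\cos\alpha$. Hence $\cos\alpha\ge c$.
By the CAT(0) inequality, the first distance in the claim is at most
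$c\sqrt{2-2c}\le4\sqrt\eta$. The second estimate follows in the same way from
the first brackets.
\end{proof}

Take $i<j$ from Claim~\ref{claim:good}, and put
$g=(s_1\cdots s_{j-1})(s_1\cdots s_{i-1})^{-1}$, $y=x_{i-1}$ and $y'=x_i$.
Since $s_i=s_j$, we have
$$gy=x_{j-1}\qquad\mbox{and}\qquad gy'=x_j.$$
Apply the first estimate of Claim~\ref{claim:head} to $(a,b)=(i-1,j-1)$ and to
$(a,b)=(i-1,i)$. As $H(y,y')$ is within $1-c=8\eta$ of $y'$, we find that
$$u=H(y,gy)\quad\mbox{satisfies}\quad d(u,y')\le\beta.$$
Likewise, the second estimate for $(i-1,j)$ and $(j-1,j)$ shows that
$H(gy',y)$ is within $\beta$ of $gy$. Applying $g^{-1}$, we find that
$$v=H(y',g^{-1}y)\quad\mbox{satisfies}\quad d(v,y)\le\beta.$$

Let $\psi(p)=d(g^{-1}y,p)$. Since $v$ lies on $[y',g^{-1}y]$,
$$\psi(u)\ge\psi(y')-\beta=\psi(v)+c-\beta\ge\psi(y)+c-2\beta.$$
Thus $\psi$ has average slope at least $1-2\beta/c$ on the initial part $[y,u]$
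of $[y,gy]$. By convexity the same bound holds on all of $[y,gy]$.
As $\psi(y)=d(y,gy)\ge c$, we conclude that
$$d(y,g^2y)=\psi(gy)\ge(2-2\beta/c)\,d(y,gy)>(2-\eps)\,d(y,gy).$$
\end{proof}

In finite dimension the word length of $g$ can be bounded. We use a standard
rescaling argument, which appears for instance in~\cite{Sha00}.

\begin{theorem}\label{thm:uniform}
For all $n\ge1$ and $\eps>0$ there is an integer $N(n,\eps)$ with the following
property. If $S$ acts on a CAT(0) space of dimension at most $n$ and has no
common fixed point, then $S^{N(n,\eps)}$ contains an $\eps$-straight element.
\end{theorem}

\begin{proof}
Suppose not. Then for each $k$ there is a set $S_k$, acting without a common fixed
point on a CAT(0) space $X_k$ of dimension at most $n$, such that $(S_k)^k$ has no
$\eps$-straight element. Fixed point sets are convex. By
Theorem~\ref{thm:dim}~(ii), some $n+1$ elements of $S_k$, repetitions allowed,
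already have no common fixed point. They define an action on $X_k$ of the free
group $\Gamma$ of rank $n+1$. Let $T\subset\Gamma$ consist of the identity, the
free generators and their inverses. The function $\delta_T$ is continuous and
positive on $X_k$.

There is a point $o_k\in X_k$ such that
$$\delta_T(y)\ge\tfrac12\delta_T(o_k)\qquad\mbox{whenever }
d(y,o_k)\le k\,\delta_T(o_k).$$
Otherwise we could pass repeatedly from a point to a point violating its
inequality. This would give a Cauchy sequence whose limit is a zero of $\delta_T$.

Rescale $X_k$ so that $\delta_T(o_k)=1$. Then $\Gamma$ acts on
$X=\lim_\omega(X_k,o_k)$ with $\delta(T)\ge1/2$, and $J(X)<1/\sqrt2$ by
Lemma~\ref{lem:J}. By Theorems~\ref{thm:positive} and~\ref{thm:straight}, there
are $g\in\Gamma$ and $y=(y_k)\in X$ with $d(y,g^2y)>(2-\eps)\,d(y,gy)$.
This inequality is strict, so it holds for $y_k$ for $\omega$-almost every $k$.
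For such a $k\ge|g|$, the image of $g$ is an $\eps$-straight element of
$(S_k)^k$, a contradiction.
\end{proof}

\section{Periodically geodesic elements}

A rotation of the plane through a small angle is almost straight. The next two
lemmas show that a complex has no automorphisms of this kind. They are a form of
angle rigidity; compare~\cite{CM09}.

\begin{lemma}\label{lem:elliptic}
Let $g$ be an isometry of a CAT(0) space, and let $A>0$. Suppose that for every
point $x$ there is a fixed point $o$ of $g$ with $d(x,o)\le A\,d(x,gx)$.
Then $g$ is not $(2A+1)^{-2}$-straight.
\end{lemma}

\begin{proof}
Take $x$ with $gx\ne x$ and rescale so that $d(x,gx)=1$. Put $R=d(x,o)\le A$,
$D=d(g^{-1}x,gx)=d(x,g^2x)$ and $\eta=\sqrt{1-D^2/4}$. Let $p$ be the midpoint
of $[g^{-1}x,gx]$. By \eqref{eq:CN}, $d(x,p)\le\eta$ and
$d(o,p)^2\le R^2-D^2/4$. Hence
$$1-\eta\le1-\eta^2=D^2/4\le\bigl(R-d(o,p)\bigr)\bigl(R+d(o,p)\bigr)\le2A\eta.$$
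So $\eta\ge1/(2A+1)$, and $D=2\sqrt{1-\eta^2}\le2-\eta^2\le2-(2A+1)^{-2}$.
\end{proof}

\begin{lemma}\label{lem:cells}
For every finite set $\Sigma$ of shapes there is $A>0$ with the following
property. If $g$ is an elliptic automorphism of a CAT(0) complex $X$ with shapes
in $\Sigma$, then $d(x,\Fix g)\le A\,d(x,gx)$ for all $x\in X$.
\end{lemma}

\begin{proof}
After two barycentric subdivisions, $X$ is a simplicial complex whose shapes
lie in a finite set determined by $\Sigma$~\cite[I.7]{BH99}. Label each vertex by
the dimension of the cell of the first subdivision of which it is the barycentre.
Then $g$ preserves labels, and the vertices of a simplex have distinct labels.

Let $(x_v)$ be the barycentric coordinates of $x$, indexed by the vertices.
(On a hyperbolic simplex they are defined by radial projection in the
hyperboloid model.) They satisfy $(gx)_{gv}=x_v$. Put
$\|x-y\|=\sum_v|x_v-y_v|$. On each simplex this distance is $L$-bi-Lipschitz to
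the metric of the simplex, for some $L$ depending only on $\Sigma$. Since $d$ is
the induced path metric, $\|x-y\|\le L\,d(x,y)$ for all $x,y\in X$. Also
$d(x,y)\le L\|x-y\|$ if $x$ and $y$ lie in one simplex.

First suppose that $d(x,gx)<1/L$. Let $\mu$ be the sum of the $x_v$ over the
vertices with $gv\ne v$. If $x_v>0$ and $gv\ne v$, then $x_{gv}=0$, because $v$
and $gv$ have the same label. Therefore
$$\mu\le\|x-gx\|\le L\,d(x,gx)<1.$$
Set the coordinates of $x$ at the moved vertices equal to zero, and divide the
others by $1-\mu$. This gives a fixed point $x'$ of $g$, in a simplex containing
$x$, with $\|x-x'\|=2\mu$. Hence $d(x,\Fix g)\le2L^2d(x,gx)$.

Now let $x$ be arbitrary, and let $o$ be its projection to $\Fix g$.
Let $p\in[o,x]$ satisfy $d(o,p)=\theta\,d(o,x)$. Then
$d(p,\Fix g)=\theta\,d(x,\Fix g)$, and $d(p,gp)\le\theta\,d(x,gx)$ by convexity.
For small $\theta>0$ the first case applies to $p$. Dividing by $\theta$ proves
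the lemma with $A=2L^2$.
\end{proof}

\begin{theorem}\label{thm:main}
For every finite set $\Sigma$ of shapes there is an integer $N$ with the
following property. If $S$ acts by automorphisms on a CAT(0) complex with
shapes in $\Sigma$, then either $\langle S\rangle$ fixes a point or
$S^N$ contains a hyperbolic element.
\end{theorem}

\begin{proof}
Let $n\ge1$ bound the dimensions of the shapes, and take $A$ from
Lemma~\ref{lem:cells}. Put $\eps=(2A+1)^{-2}$ and $N=N(n,\eps)$.
If $\langle S\rangle$ fixes no point, Theorem~\ref{thm:uniform} gives an
$\eps$-straight element $g\in S^N$. It is not elliptic, by
Lemmas~\ref{lem:elliptic} and~\ref{lem:cells}. So it is hyperbolic by
Theorem~\ref{thm:semisimple}.
\end{proof}

\begin{corollary}\label{cor:elliptic}
Let a group $\Gamma$ act locally elliptically by automorphisms on a CAT(0)
complex $X$. If $\Gamma$ is finitely generated, it fixes a point of $X$.
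In general it fixes a point of $X$ or a point at infinity.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:main}. For the second, apply
Theorem~\ref{thm:dim}~(iii) to the fixed point sets of the finitely generated
subgroups.
\end{proof}

The Davis realization of a building of finite rank is a CAT(0) complex whose
shapes depend only on the Coxeter system~\cite{Dav98}. A group of type-preserving
automorphisms fixes a point of it exactly when it stabilizes a spherical residue.
This gives a uniform version of the conjecture of Marquis.

\begin{corollary}
For every Coxeter system of finite rank there is an integer $N$ with the following
property. Let $S$ act by type-preserving automorphisms on a building of that
type. If each element of $S^N$ stabilizes a spherical residue, then so does
$\langle S\rangle$.
\end{corollary}

In Corollary~\ref{cor:elliptic}, automorphisms cannot be replaced by arbitrary
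isometries. The following example is well known; see~\cite{BF21}.

\begin{example}
Take two matrices that freely generate a free subgroup of $SU(2)$. Let them act on
$\mathbb C^2$ as rotations about two different points. No nontrivial element of
$SU(2)$ has eigenvalue $1$, so every nontrivial element of the resulting group has
exactly one fixed point. The two generators have no common fixed point.
\end{example}

\section{Torsion groups}

\begin{theorem}\label{thm:torsion}
\mbox{}
\begin{enumerate}
\item[(i)] For all $n,q\ge1$ there is an integer $N$ with the following property.
If $S$ acts on a CAT(0) space of dimension at most $n$, and every element of $S^N$
has order at most $q$, then $\langle S\rangle$ fixes a point.
\item[(ii)] Every torsion subgroup of a CAT(0) group is finite.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $g$ have order at most $q$. The orbit $\langle g\rangle x$ lies in the closed
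ball of radius $(q/2)\,d(x,gx)$ about $x$. So does its centre, which $g$ fixes.
By Lemma~\ref{lem:elliptic}, $g$ is not $(q+1)^{-2}$-straight.

\smallskip(i)\ \ By Theorem~\ref{thm:uniform} we may take $N=N(n,(q+1)^{-2})$.

\smallskip(ii)\ \ Let $G$ act properly and cocompactly on a proper CAT(0) space
$X$. By Lemma~\ref{lem:J}~(ii) we may assume that $J(X)<1/\sqrt2$. The finite
subgroups of $G$ fall into finitely many conjugacy classes~\cite[II.2.8]{BH99},
so their orders are bounded by some $q$.

Let $T$ be a torsion subgroup, and let $S\subset T$. No element of
$\langle S\rangle$ is $(q+1)^{-2}$-straight. Hence $t(S)=0$ by
Theorem~\ref{thm:straight}, and $\delta(S)=0$ by Theorem~\ref{thm:positive}.
Choose points $x_k$ with $\delta_S(x_k)\to0$. After passing to a subsequence,
there are $h_k\in G$ such that $h_kx_k$ converges to a point $x$. Since the action
is proper, the sets $h_kSh_k^{-1}$ all coincide along a further subsequence.
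This common set fixes $x$. Thus $\langle S\rangle$ is finite, of order at most
$q$. As $S$ was arbitrary, $T$ has at most $q$ elements.
\end{proof}

Finite dimension is needed in (i), since there are infinite Burnside groups that
act without a fixed point on infinite-dimensional CAT(0) cube
complexes~\cite{Osa18}.

\section{Spaces of finite combinatorial dimension}

For a metric space $X$, let $P(X)$ be the set of functions $f\colon X\to\R$ with
$f(y)+f(z)\ge d(y,z)$ for all $y,z$. Its minimal elements, with the supremum
metric, form the \emph{injective hull} $E(X)$. The space $X$ embeds isometrically
in $E(X)$, and its isometries act on $P(X)$ and $E(X)$. There is a map
$\pi\colon P(X)\to E(X)$ that commutes with these isometries and satisfies
$d(\pi f,\pi f')\le\sup|f-f'|$; see~\cite[\S3]{Lan13}.

The space $X$ has \emph{combinatorial dimension at most $n$} if the injective hull
of each finite subset has dimension at most $n$. Dress~\cite[Theorem 9]{Dre84}
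showed that this is equivalent to the following condition. For all points $x_u$
indexed by $u\in\{\pm1,\ldots,\pm(n+1)\}$, some permutation
$\sigma\ne-\mathrm{id}$ of the indices satisfies
\begin{equation}\label{eq:dress}
\sum_ud(x_u,x_{-u})\le\sum_ud(x_u,x_{\sigma(u)}).
\end{equation}
The condition passes from $X$ to $E(X)$; see~\cite{Dre84,JL22}.

\begin{lemma}\label{lem:triangular}
Let $X$ have combinatorial dimension at most $n$. There are no points $x_u\in X$
and numbers $r_u$, indexed by $u\in\{\pm1,\ldots,\pm(n+1)\}$, such that
\begin{enumerate}
\item[(a)] $d(x_u,x_v)\le r_u+r_v$ for all $u,v$, with equality if $v=-u$;
\item[(b)] the inequality is strict if $u$ and $v$ have the same sign;
\item[(c)] the inequality is strict if $u=-a$ and $v=b$ with $0<b<a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that they exist. By (a), the left side of \eqref{eq:dress} equals
$2\sum_ur_u$, and so $d(x_u,x_{\sigma(u)})=r_u+r_{\sigma(u)}$ for every $u$.
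By (b), $\sigma$ reverses signs. By (c), $\sigma(-a)\ge a$ and $-\sigma(a)\le a$
for all $a>0$. A permutation of $\{1,\ldots,n+1\}$ that moves no number down, or
no number up, is the identity. Hence $\sigma=-\mathrm{id}$, a contradiction.
\end{proof}

Below, condition (b) comes from a repetition of colours. The use of a
lexicographically least word to obtain (c) is borrowed from the proof of
Ufnarovskij's independence theorem in ring theory~\cite{Ufn85}.

\begin{theorem}\label{thm:exact}
Let $S$ act on a metric space $X$ of combinatorial dimension at most $n$, where
$n\ge1$. Put $K=n(\#S)^2$.
\begin{enumerate}
\item[(i)] $d(x,gx)\le|g|\,t(S)+(K+1)\,\delta_S(x)$ for all $x\in X$ and
$g\in\langle S\rangle$.
\item[(ii)] There are $1\le k\le K$ and $g\in S^k$ such that $t(g)=k\,t(S)$ and
$g$ is periodically geodesic at a point of $E(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i)\ \ Let $\lambda>t(S)$, and give each word $s_1\cdots s_m$ in $S$ the value
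$d(x,s_1\cdots s_mx)-\lambda m$. Excluding countably many $\lambda$, we may assume
that words of different lengths have different values. Let $s_1\cdots s_m$ be a
word of largest value, and call this value $M$.

Suppose that $m>K+1$, and colour each $i\in\{1,\ldots,m-1\}$ by $(s_i,s_{i+1})$.
Some $n+1$ distinct indices $i_1,\ldots,i_{n+1}$ have the same colour. Put
\begin{align*}
x_{-a}&=(s_1\cdots s_{i_a})^{-1}x, & r_{-a}&=M/2+\lambda i_a,\\
x_a&=s_{i_a+1}\cdots s_mx, & r_a&=M/2+\lambda(m-i_a).
\end{align*}
The distance $d(x_{-a},x_b)$ is the displacement of $x$ by a word of length
$i_a+m-i_b$. So it is at most $r_{-a}+r_b$, with equality exactly when $a=b$.
Since the colours agree, two letters cancel in the words that give
$d(x_{-a},x_{-b})$ and $d(x_a,x_b)$. These distances are therefore at most
$r_{-a}+r_{-b}-2\lambda$ and $r_a+r_b-2\lambda$. This contradicts
Lemma~\ref{lem:triangular}.

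Hence $m\le K+1$ and $M\le(K+1)\,\delta_S(x)$. Every $g$ satisfies
$d(x,gx)\le\lambda|g|+M$, and (i) follows by letting $\lambda\to t(S)$.

\smallskip(ii)\ \ If $t(S)=0$, take $g=1$. Otherwise rescale so that $t(S)=1$.
By (i) the function $f_1$ of \S2.3 is finite. It belongs to $P(X)$, because
$f_1(y)\ge d(y,x)$. By \eqref{eq:almost}, the point $p=\pi f_1\in E(X)$ satisfies
$\delta_S(p)\le1$.

Call a word $s_1\cdots s_m$ \emph{geodesic} if $d(p,s_1\cdots s_mp)=m$.
Call an infinite word geodesic if all its prefixes are. Subwords of geodesic words
are geodesic, and by \eqref{eq:fekete} there are geodesic words of every length.
So the infinite geodesic words form a nonempty compact set. Order $S$, and let
$w=s_1s_2\cdots$ be the lexicographically least of them. Write
$w_i=s_{i+1}s_{i+2}\cdots$.

Suppose that $w_1,\ldots,w_{K+1}$ are distinct. With the same colouring as before,
choose indices $i_1,\ldots,i_{n+1}\le K+1$ of one colour, numbered so that
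$w_{i_1}<\cdots<w_{i_{n+1}}$. If $b<a$, the infinite word
$s_1\cdots s_{i_a}w_{i_b}$ is smaller than $w$, so it is not geodesic.
Choose $m\ge1$ so large that, for all $b<a$, its prefix of length $i_a+m$ is not
geodesic. Put
$$x_{-a}=(s_1\cdots s_{i_a})^{-1}p,\quad r_{-a}=i_a,\qquad
x_a=s_{i_a+1}\cdots s_{i_a+m}\,p,\quad r_a=m.$$
Conditions (a) and (c) of Lemma~\ref{lem:triangular} hold by construction, and (b)
holds by the same cancellation as in (i). This is impossible in $E(X)$.

Therefore $w_i=w_{i+k}$ for some $i\ge1$ and $1\le k\le K$. Every power of the word
$g=s_{i+1}\cdots s_{i+k}$ is then a subword of $w$. Hence $d(p,g^mp)=mk$ for all
$m\ge1$, which proves (ii).
\end{proof}

\begin{corollary}
In the situation of Theorem~\ref{thm:exact}, suppose that every element of $S^K$
has bounded orbits. Then $\langle S\rangle$ has bounded orbits.
\end{corollary}

\begin{proof}
Part (ii) of the theorem gives $t(S)=0$, and part (i) then bounds the orbits.
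\end{proof}

\end{document}
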